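# A note on a mean value of zeta and *L*-functions of total degree five

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $L(s)$ be attached to a holomorphic or Maass Hecke cusp form for the full modular group. We prove an asymptotic formula, with a power saving, for the smoothed mean of $|L(\frac12+it)|^2\zeta(\frac12+it)$. This carries the theory of cuspidal mean values on the critical line from total degree four to total degree five, with no hypothesis and no auxiliary family. The short part of the zeta-function is treated in the Kirillov model, where possible exceptional eigenvalues are shown not to shorten the admissible range. The long part is transformed into a trilinear form in hyper-Kloosterman sums.

**1.** We first fix the notation. We write $e(x)=\exp(2\pi ix)$. The parameter $T$ is large, $\varepsilon>0$ is arbitrarily small and $B$ is arbitrarily large; the last two may change from line to line. A term $O(T^{-B})$ is called negligible.

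Let $\mathrm G=\mathrm{PSL}(2,\mathbb R)$, $\Gamma=\mathrm{PSL}(2,\mathbb Z)$, and
$$\mathrm n[x]=\begin{bmatrix}1&x\\&1\end{bmatrix},\qquad \mathrm a[y]=\begin{bmatrix}\sqrt y&\\&1/\sqrt y\end{bmatrix}.$$
One Haar measure is used at all levels, so $\Gamma_0(r)\backslash \mathrm G$ has volume $\ll r^{1+\varepsilon}$. The orthogonal complement of the constants in $L^2(\Gamma_0(r)\backslash \mathrm G)$ is a direct integral of irreducible representations $V$, cuspidal or Eisenstein. We denote the spectral integral by $\int_{[r]}dV$.

The Casimir element $\Omega$ acts on $V$ by $\nu_V^2-\frac14$. There are three cases: $\nu_V\in i\mathbb R$; $\nu_V+\frac12\in\mathbb N$, the discrete series; and $V$ exceptional, in which case $0<\nu_V\le\frac14$ by Selberg's theorem. Put $\vartheta_V=\nu_V$ in the last case and $\vartheta_V=0$ otherwise.

The Kirillov map $\mathcal K$ embeds $V$ isometrically in $L^2(\mathbb R^\times,d^\times y)$, where $d^\times y=dy/|y|$. There $\mathrm n[x]$ acts as multiplication by $e(xy)$, and the diagonal group acts by dilations. If $\Psi$ and its derivatives decay rapidly in the cusps, then for $h\ne0$
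$$\int_0^1\Psi(\mathrm n[x]\mathrm a[y])e(-hx)\,dx=\int_{[r]}\frac{\varrho_V(h)}{\sqrt{|h|}}\,\mathcal K\Psi_V(hy)\,dV.\tag{1}$$
Here $\Psi_V$ is the component of $\Psi$ in $V$, and the $\varrho_V(h)$ are the normalized Fourier coefficients at infinity; see [3], [4], [16].

For $1\le H\le H'\le2H$ put $\Sigma_V=\sum_{H\le h\le H'}\varrho_V(\pm h)$. Theorems 2 and 7 of Deshouillers and Iwaniec [8] give, for $R,Z\ge1$,
$$\int_{[r]}\frac{|\Sigma_V|^2}{(1+|\nu_V|)^4}\,dV\ll\Big(1+\frac{H^{1+\varepsilon}}r\Big)H,\tag{2}$$
$$\sum_{r\le R}\ \sum_{V\ \text{exceptional of level }r}Z^{2\vartheta_V}|\Sigma_V|^2\ll(RH)^\varepsilon\big(R+H+\sqrt{HZ}\big)H.\tag{3}$$

We also need the behaviour of Kirillov functions near the origin. Let $\psi\in V$ be smooth, with Sobolev norm $S(\psi)$ of order two, and put $k(u)=e^{u/2}\mathcal K\psi(\pm e^{-u})$. We claim that, uniformly in $V$ and in $0\le u_0\le u$,
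$$|k(u)|+|k'(u)|\ll(1+|\nu_V|)(1+u)e^{\vartheta_V(u-u_0)}\big(|k(u_0)|+|k'(u_0)|+S(\psi)\big).\tag{4}$$

To prove this, write $\Omega=\mathbf h^2-\mathbf h+\mathbf x\mathbf x^-$, where $\mathbf h$ acts as $y\,d/dy$, $\mathbf x$ acts as $2\pi iy$, and $\mathbf x^-$ is the opposite nilpotent element. We have $|\mathcal K\psi(y)|^2\le2\|\psi\|\|\mathbf h\psi\|$. Applying this to $\psi$, $\mathbf h\psi$ and $\mathbf x^-\psi$, we get $k(0),k'(0)\ll S(\psi)$ and, with $\nu=\nu_V$,
$$k''-\nu^2k=\mp2\pi i\,e^{-u/2}\mathcal K(\mathbf x^-\psi)(\pm e^{-u})\ll e^{-u/2}S(\psi).$$
Outside the discrete series, (4) follows by variation of constants, since $|\nu^{-1}\sinh\nu u|\le ue^{\vartheta_Vu}$.

In the discrete series put $z=k'+\nu k$, so that $z'-\nu z\ll S(\psi)$. Since $e^{-u/2}z$ is square integrable and $\nu\ge\frac12$, we have $e^{-\nu u}z\to0$. Integration from infinity gives $z\ll S(\psi)$. Solving $k'+\nu k=z$ now gives (4).

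**2.** Fix a Hecke invariant irreducible cuspidal subspace $A$ of $L^2(\Gamma\backslash\mathrm G)$, in the principal or the discrete series. Let $\lambda(n)$ be its Hecke eigenvalues, which are real, and put
$$L(s)=\sum_{n\ge1}\frac{\lambda(n)}{n^s},\qquad \mathcal R(s)=\sum_{n\ge1}\frac{\lambda(n)^2}{n^s}=\frac{\zeta(s)L(s,\mathrm{sym}^2A)}{\zeta(2s)}.$$
We shall use Rankin's bound $\sum_{n\le x}\lambda(n)^2\ll x$ freely; it implies $\lambda(n)\ll\sqrt n$.

Fix $w\in C_c^\infty(0,\infty)$. From now on implied constants may depend on $A$ and $w$. Our object is
$$\mathcal M(T)=\int_{-\infty}^\infty\big|L(\tfrac12+it)\big|^2\zeta(\tfrac12+it)\,w(t/T)\,dt.$$
Its evaluation is the Theorem in Section 9.

If $L_\infty$ is the gamma factor of $L$, the functional equation gives
$$|L(\tfrac12+it)|^2=\frac1{\pi i}\int_{(\varepsilon)}\prod_\pm\Big(L(\tfrac12\pm it+s)\frac{L_\infty(\frac12\pm it+s)}{L_\infty(\frac12\pm it)}\Big)e^{s^2}\frac{ds}s.$$
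For $t\asymp T$ and $|\mathrm{Im}\,s|\le\log T$, the product of the two gamma quotients is $(t/2\pi)^{2s}(1+O(T^{\varepsilon-1}))$. The remaining part of the contour is negligible. By the classical mean square bound for $L$ and the convexity bound for $\zeta$, the $O$-term contributes $O(T^{1/4+\varepsilon})$ to $\mathcal M(T)$.

Let $\omega$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $U(x)=\omega(x/2)-\omega(x)$, and set
$$\eta=10^{-4},\qquad R_0=T^{1/2-\eta}.$$
Choose $j_0$ with $2^{j_0}R_0\asymp T^2$. Then $\zeta(\frac12+it)$ differs negligibly from $\sum_r r^{-1/2-it}\omega(r/2^{j_0}R_0)$. Hence
$$\mathcal M(T)=J_0+\sum_{\substack{R=2^jR_0\\0\le j<j_0}}J_R+O(T^{1/4+\varepsilon}),\tag{5}$$
where
$$J_0=\sum_r\frac{\omega(r/R_0)}{\sqrt r}I(r),\qquad J_R=\sum_r\frac{U(r/R)}{\sqrt r}I(r),$$
$$I(r)=2\sum_{m,n}\frac{\lambda(m)\lambda(n)}{\sqrt{mn}}\int\Big(\frac n{rm}\Big)^{it}W\Big(\frac{4\pi^2mn}{t^2}\Big)w(t/T)\,dt.\tag{6}$$
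Here $W(x)=\frac1{2\pi i}\int_{(1)}x^{-s}e^{s^2}ds/s$ satisfies $x^jW^{(j)}(x)\ll(1+x)^{-B}$. Up to a negligible error, (6) may be restricted to
$$mn\le T^{2+\varepsilon},\qquad |\log(rm/n)|\le T^{\varepsilon-1}.\tag{7}$$

**3.** Let $I^*(r)$ be the part of (6) with $h=rm-n\ne0$. In this section and the next we prove that
$$\sum_{R/2<r\le R}|I^*(r)|\ll RT^{3/4+\varepsilon}\qquad(1\le R\le T^{1/2}).\tag{8}$$

Localize smoothly to $n\asymp X$, and split the range of $\pm h$ into dyadic intervals of size $H$. By (7) we may assume
$$X\le T^{1+\varepsilon}R^{1/2},\qquad 1\le H\le XT^{\varepsilon-1}.\tag{9}$$
The integral in (6) equals
$$T\int(1+h/n)^{-iT\tau}W\Big(\frac{4\pi^2n(n+h)}{rT^2\tau^2}\Big)w(\tau)\,d\tau.$$
Each application of $n\partial_n$ or $h\partial_h$ to this expression costs at most $T^\varepsilon$. We apply Mellin inversion in $n$ and partial summation in $h$. This reduces (8) to the bound
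$$\sum_{r\le R}\Big|\sum_{H\le\pm h\le H'}D_r(h)\Big|\ll RT^{-1/4+\varepsilon},\qquad D_r(h)=\sum_{rm-n=h}\frac{\lambda(m)\lambda(n)}{\sqrt{mn}}\,\overline{v_2(n/X)}.\tag{10}$$
Here $H'\le2H$ and $v_2$ are independent of $r$, the support of $v_2$ lies in $[\frac12,5]$, and $v_2^{(j)}\ll T^{j\varepsilon}$.

Fix $v_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac14,6]$. As in [3] and [16], the inverse Kirillov map supplies $\Phi_1,\Phi_2\in A$ with
$$\Phi_i(\mathrm n[x]\mathrm a[y])=\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}v_i(ny)e(nx).$$
Their Sobolev norms of any fixed order are $\ll T^\varepsilon$, and hence so are the sup-norms of their derivatives. The function
$$\Psi(\mathrm g)=\Phi_1(\mathrm a[r]\mathrm g)\overline{\Phi_2(\mathrm g)}$$
is $\Gamma_0(r)$-automorphic, and its $h$-th Fourier coefficient at $y=1/X$ is $D_r(h)$. Let $k_V$ be the function $k$ of Section 1 for $\psi=\Psi_V$, taken with the sign of $h$. Then (1) reads
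$$D_r(h)=X^{-1/2}\int_{[r]}\varrho_V(h)\,k_V\big(\log(X/|h|)\big)\,dV.\tag{11}$$
By Parseval's formula,
$$\sum_{r\le R}\int_{[r]}(1+|\nu_V|)^6S(\Psi_V)^2\,dV\ll R^2T^\varepsilon.\tag{12}$$

**4.** The choice $u_0=0$ in (4) would lose too much on the exceptional spectrum. We show that one may start at $u_0\approx\log Y$, where $Y=R^{1/2}$, with no loss on average:
$$\sum_{r\le R}\ \sum_{V\ \text{exceptional}}\ \int_{\log Y}^{1+\log Y}\big(|k_V(u)|^2+|k_V'(u)|^2\big)\,du\ll R^2T^\varepsilon.\tag{13}$$
The function $-k_V'$ is attached to $(\mathbf h-\frac12)\Psi$, which is a sum of two products of the same kind as $\Psi$. It therefore suffices to treat $k_V$.

Write $\Psi^x(\mathrm g)=\Psi(\mathrm g\,\mathrm n[x])$. The operator $\Psi\mapsto\int\exp(-\pi x^2/Y^2)\Psi^x\,dx$ is positive on the constants, and it multiplies Kirillov functions by $Y\exp(-\pi Y^2y^2)$. Thus
$$\sum_{V\ \text{exceptional}}\int_{\log Y}^{1+\log Y}|k_V|^2du\ll Y\int_{[r]}\int_{|y|\le1/Y}|\mathcal K\Psi_V|^2\,d^\times y\,dV\ll\int e^{-\pi x^2/Y^2}|\langle\Psi^x,\Psi\rangle|\,dx.\tag{14}$$

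We regroup the four factors in $\langle\Psi^x,\Psi\rangle$, a device of Michel and Venkatesh [14]. Put $\phi_i=\Phi_i^x\overline{\Phi_i}$. Folding the integral gives
$$\langle\Psi^x,\Psi\rangle=\langle\mathcal T_r\phi_1,\phi_2\rangle_{\Gamma\backslash\mathrm G},\qquad \mathcal T_r\phi(\mathrm g)=\sum_{\gamma\in\Gamma_0(r)\backslash\Gamma}\phi(\mathrm a[r]\gamma\mathrm g).$$
In terms of the normalized Hecke operators $\mathrm T(n)$, we have $\mathcal T_r=\sum_{d^2|r}\mu(d)(r/d^2)^{1/2}\mathrm T(r/d^2)$. We now decompose at level one.

On the constants $\mathcal T_r$ has eigenvalue $\ll r^{1+\varepsilon}$. The mean of $\phi_i$ is a constant multiple of $\int|v_i(y)|^2e(xy)\,d^\times y$, which is $\ll T^\varepsilon(1+|x|)^{-1}$.

On a Hecke invariant constituent with parameter $\nu$, the eigenvalues $\tau(n)$ of $\mathrm T(n)$ satisfy
$$\sum_{n\le N}|\tau(n)|\ll N^{1+\varepsilon}(1+|\nu|)^\varepsilon.$$
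For Maass forms this is Iwaniec's estimate [10, Theorem 8.3]. For the other constituents it follows from Deligne's bound or the divisor bound.

We have $\|\phi_i\|\ll T^\varepsilon$ and $\|\Omega\phi_i\|\ll T^\varepsilon(1+|x|)^4$. By Hölder's inequality, the factor $(1+|\nu|)^\varepsilon$ therefore costs only $(T(1+|x|))^\varepsilon$. Consequently
$$\sum_{r\le R}|\langle\Psi^x,\Psi\rangle|\ll T^\varepsilon\big(R^2(1+|x|)^{-2}+R^{3/2}(1+|x|)^\varepsilon\big).$$
Since $YR^{3/2}=R^2$, this and (14) prove (13).

For exceptional $V$ we apply (4) with the $u_0\in[\log Y,1+\log Y]$ that minimizes $|k_V|^2+|k_V'|^2$. For all other $V$ we take $u_0=0$. By (9), $X/H$ is much larger than $Y$. Hence (12) and (13) give, for $e^u\asymp X/H$,
$$|k_V(u)|+|k_V'(u)|\le\frac{E_V}{(1+|\nu_V|)^2}\Big(\frac X{HY}\Big)^{\vartheta_V},\qquad\sum_{r\le R}\int_{[r]}E_V^2\,dV\ll R^2T^\varepsilon.$$

Put $Z=\max(1,R^2/H)$. Since $\vartheta_V\le\frac14$, (9) implies
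$$(X/HY)^{2\vartheta_V}\le Z^{2\vartheta_V}(1+XR^{-5/2})^{1/2}\ll Z^{2\vartheta_V}T^{1/2+\varepsilon}R^{-1}.$$
We insert (11) in (10), sum by parts in $h$, and apply Cauchy's inequality with (2) and (3). As $H\ll RT^\varepsilon$, the sum over $r$ in (10) is
$$\ll T^\varepsilon X^{-1/2}\cdot R\cdot(RH)^{1/2}\cdot T^{1/4}R^{-1/2}\ll RT^{-1/4+\varepsilon}.$$
This proves (8).

**5.** By (8), the terms $I^*(r)$ contribute $O(T^{3/4+\varepsilon}R_0^{1/2})=O(T^{1-\eta/2+\varepsilon})$ to $J_0$. The terms with $n=rm$ contribute
$$\int w(t/T)\,\frac2{(2\pi i)^2}\int_{(\varepsilon)}\int_{(\varepsilon)}\mathcal Z(1+s+z,1+2s)\Big(\frac t{2\pi}\Big)^{2s}R_0^z\,\tilde\omega(z)\,e^{s^2}\frac{ds}s\,dz\,dt,$$
where $\tilde\omega$ is the Mellin transform of $\omega$ and
$$\mathcal Z(u,v)=\sum_{r,m}\frac{\lambda(m)\lambda(rm)}{r^um^v}=L(u)\mathcal R(v)\prod_p\Big(1-\frac{\lambda(p)}{p^u(p^v+1)}\Big).\tag{15}$$
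The factorization follows from the Hecke relation
$$\lambda(rm)=\sum_{d|(r,m)}\mu(d)\lambda(r/d)\lambda(m/d)\tag{16}$$
and its consequence $(1+x)\sum_j\lambda(p^{j+1})\lambda(p^j)x^j=\lambda(p)\sum_j\lambda(p^j)^2x^j$. The product in (15) converges absolutely when $\mathrm{Re}\,(u+v)>1$ and $\mathrm{Re}\,v>0$.

Define $c_1$ and $c_0$ by
$$\mathcal Z(1+s,1+2s)=\frac{c_1}{4s}+\frac{c_0}2+O(s).\tag{17}$$
We move the $s$-contour to $(-\frac18)$. In the residue at $s=0$ we then move the $z$-contour to $(-\frac12)$. The shifted integrals contribute $O(T^{4/5})$, and we obtain
$$J_0=\int\Big(c_1\log\frac t{2\pi}+c_0\Big)w(t/T)\,dt+O(T^{1-\eta/2+\varepsilon}).\tag{18}$$

**6.** We turn to $J_R$, where $R\ge R_0$. Insert a dyadic partition $U(m/M)$ in (6), call the resulting piece $\mathcal J$, and put
$$X=RM,\qquad C=T/R,\qquad N=M/R.$$
By (7) we may assume $M\le T^{1/2+\varepsilon}C^{1/2}$. We may also insert $U_1(n/X)$, with a fixed $U_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,32]$.

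Apply Poisson summation in $r$, and substitute $r=(n/m)(1+\xi/T)$ in the Fourier integral. This gives
$$\mathcal J=\frac1M\sum_{c\in\mathbb Z}\sum_{m,n}\lambda(m)\lambda(n)\,e\Big(\frac{cn}m\Big)F\Big(\frac cC,\frac mM,\frac nX\Big),$$
where $F(z,x,y)=2U(x)U_1(y)\int\Theta(\xi)e(zy\xi/x)\,d\xi$ and
$$\Theta(\xi)=U\Big(\frac yx\Big(1+\frac\xi T\Big)\Big)\int\Big(1+\frac\xi T\Big)^{-\frac12-iT\tau}W\Big(\frac{4\pi^2MXxy}{T^2\tau^2}\Big)w(\tau)\,d\tau.$$

On the support we have $1+\xi/T\asymp1$. Partial integration in $\tau$ shows that $\Theta$ and its derivatives in $x,y$ are Schwartz functions of $\xi$, uniformly in all parameters. Hence all derivatives of $F$ are bounded. Partial integration in $\xi$ shows that $F\ll(T(1+|z|))^{-B}$ unless $z$ lies in a fixed compact subset of $(0,\infty)$. We may therefore suppose that $F$ is supported in a fixed compact subset of $(0,\infty)^3$.

We recall Voronoi's formula [12, Theorem A.4]. For $(a,q)=1$ and $v\in C_c^\infty(0,\infty)$,
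$$\sum_n\lambda(n)e\Big(\frac{an}q\Big)v\Big(\frac nX\Big)=\frac Xq\sum_\pm\sum_n\lambda(n)e\Big(\mp\frac{\bar an}q\Big)v^\pm\Big(\frac{nX}{q^2}\Big).\tag{19}$$
The Bessel transforms $v^\pm$ depend linearly on $v$ and satisfy $(y\,d/dy)^jv^\pm(y)\ll(1+y)^{-B}$.

Extract $d_1=(c,m)$, replace $c,m$ by $d_1c,d_1m$, and apply (19) to the sum over $n$. We get
$$\mathcal J=\sum_\pm\sum_{d_1}\frac{d_1}N\sum_{(c,m)=1}\sum_n\lambda(d_1m)\lambda(n)\,e\Big(\mp\frac{n\bar c}m\Big)F^\pm\Big(\frac{d_1c}C,\frac{d_1m}M,\frac{d_1^2n}N\Big).\tag{20}$$
The functions $F^\pm(z,x,y)$ have compact support in $z$ and $x$. Their logarithmic derivatives of every order are $\ll(1+y)^{-B}$.

By completion and Weil's bound, the sum over $c$ in (20) is $\ll(1+C/M)m^{1/2+\varepsilon}n^{1/2}$. Summing the other variables absolutely, we find that
$$\mathcal J\ll T^\varepsilon(M+C)(MN)^{1/2}.\tag{21}$$

**7.** For larger $N$ we transform (20) further. By reciprocity,
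$$e(\mp n\bar c/m)=e(\pm n\bar m/c)\,e(\mp n/cm).$$
In the variables of $F^\pm$ we have $n/cm=y/(zxT)$, so the last factor can be absorbed in $F^\pm$.

For every integer $a$ put
$$\mathrm{Kl}_3(a;q)=\frac1q\sideset{}{^*}\sum_{x,y\bmod q}e\Big(\frac{x+y+a\overline{xy}}q\Big).$$
This is $\ll q^\varepsilon$, by Deligne's bound and Smith's extension of it [19]. We claim that, for $(a,c)=1$,
$$\sum_{(m,c)=1}\lambda(m)e\Big(\frac{a\bar m}c\Big)v\Big(\frac m{M'}\Big)=\frac{M'}c\sum_{\substack{c=d_3q\\(d_3,q)=1}}\mu(d_3)\sum_\pm\sum_m\lambda(m)\,\mathrm{Kl}_3(\pm am\bar d_3;q)\,v^\pm\Big(\frac{mM'}{q^2}\Big).\tag{22}$$

Indeed, the function $1_{(m,c)=1}e(a\bar m/c)$ equals $c^{-1}\sum_{x\bmod c}S(a,x;c)e(-xm/c)$. Write $x/c=x'/q$ in lowest terms, with $c=d_3q$. The Kloosterman sum $S(a,d_3x';c)$ vanishes if some prime $p$ has $p\,|\,d_3$ and $p^2|\,c$. Otherwise it equals $\mu(d_3)S(a\bar d_3,x';q)$. We apply (19) and sum over $x'$, and (22) follows.

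We now treat (20) in four steps.

* Extract $d_2=(n,c)$, and replace $n,c$ by $d_2n,d_2c$.
* Remove the condition $(m,d_2)=1$ by Möbius inversion over $l_1|\,d_2$. Then separate $\lambda(d_1l_1m)$ by (16), with $l_2|\,d_1l_1$. The remaining variable $m$ is coprime to $c$ and has size $M'=M/(d_1l_1l_2)$.
* Apply (22), with $a=\pm n\overline{l_1l_2}$.
* Remove the condition $(n,q)=1$ by Möbius inversion over $d_4|(n,q)$.

Put $d=d_1d_2d_3d_4$ and $l=l_1l_2d_3$, and let
$$Q=\frac C{d_1d_2d_3},\qquad M_1=\frac{Q^2}{M'},\qquad N_1=\frac N{d_1^2d_2}.$$
Since $l_1l_2\le d_1d_2^2$, we have
$$M_1N_1=\frac{Q^2l_1l_2}{Rd_1d_2}\le\frac{QC^2}T.\tag{23}$$

The weight is now a function of $q/Q$, $m/M_1$ and $n/N_1$. It has bounded logarithmic derivatives and decays rapidly in the last two variables. We partition $m$ and $n$ dyadically, and separate the variables by Mellin inversion.

The factor in front of the sum is $R\lambda(d_1l_1/l_2)/(lq)$, up to sign, and $\lambda(d_1l_1/l_2)\ll(d_1d_2)^{1/2}$. Thus each tuple $(d_1,\dots,d_4,l_1,l_2)$ contributes to $\mathcal J$ an amount
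$$\ll T^\varepsilon\,\frac{Rd_1^{1/2}d_2}{lQ}\sup|\mathcal B|,\qquad\mathcal B=\sum_{q\asymp Q}\gamma_q\sum_{m\asymp M_2}\sum_{n\asymp N_2}\alpha_m\beta_n\,\mathrm{Kl}_3(a_qmn;q).\tag{24}$$
The supremum is over $M_2\le M_1T^\varepsilon$, $N_2\le N_1T^\varepsilon$, integers $a_q$ coprime to $q$, and coefficients with
$$|\alpha_m|\le|\lambda(m)|,\qquad|\beta_n|\le d_2^{-1/2}|\lambda(d_2n)|\,1_{d_4|n},\qquad|\gamma_q|\le1_{d_4|q}.$$
In particular $\|\alpha\|_2^2\ll M_2$ and $\|\beta\|_2^2\ll N_2$.

Estimating absolutely gives $\mathcal B\ll T^\varepsilon QM_1N_1d_4^{-3/2}$. By the equality in (23), the contribution (24) is therefore
$$\ll T^\varepsilon C^2d^{-3/2}.\tag{25}$$
There are $O(d^\varepsilon)$ tuples with a given $d$, so
$$\mathcal J\ll T^\varepsilon C^2.\tag{26}$$

**8.** The bounds (8) and (26) both lose their saving at $R=T^{1/2}$. To cross this point we need cancellation in $\mathcal B$.

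Put $P=Q^{1/600}$ and $\Delta=M_2N_2$. Assume only that $\|\alpha\|_2^2\ll M_2$, $\|\beta\|_2^2\ll N_2$ and $|\gamma_q|\le1$. We shall prove that
$$\mathcal B\ll Q^{1+\varepsilon}\Delta/P\qquad\text{if}\quad Q/P\le\Delta\le Q^{11/10}\ \text{ and }\ \min(M_2,N_2)\ge Q^{1/7}.\tag{27}$$

There are $O(Q/P)$ moduli whose squarefull part exceeds $P^2$, and we estimate their contribution absolutely. We divide the other moduli into two classes.

The first class consists of those $q=q_1p$ with a prime $p>Q/P^8$. For these we use the theorem of Kowalski, Michel and Sawin [11, Theorem 1.1]. It states that if $p\nmid a$, $1\le M_0\le N_0<p$ and $p^{1/4}<M_0N_0<p^{5/4}$, then
$$\sum_{m\le M_0}\sum_{n\le N_0}\alpha_m\beta_n\mathrm{Kl}_3(amn;p)\ll p^\varepsilon\|\alpha\|_2\|\beta\|_2(M_0N_0)^{1/2}\big(M_0^{-1/2}+(M_0N_0)^{-3/16}p^{11/64}\big).$$
We have $\mathrm{Kl}_3(a;q_1p)=\mathrm{Kl}_3(a\bar p^3;q_1)\mathrm{Kl}_3(a\bar q_1^3;p)$. Splitting $m$ and $n$ into classes modulo $q_1$ makes the first factor constant, and by Cauchy's inequality this costs a factor $q_1\ll P^8$. The conditions in (27) imply those of the theorem, with the shorter variable taken as $m$. Each such modulus therefore contributes
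$$\ll Q^\varepsilon\Delta P^8\big(Q^{-1/14}+P^{3/16}Q^{-1/64}\big)\ll Q^\varepsilon\Delta/P.$$

Every modulus of the second class has a factorization $q=q_1q_2$ with
$$(q_1,q_2)=1,\qquad q_2\ \text{squarefree},\qquad P^2\le q_2\le Q/P^8.$$
To see this, consider the primes that divide $q$ exactly once. If one of them is at least $P^2$, take it as $q_2$. Otherwise multiply them together until the product reaches $P^2$. We fix one such factorization for each $q$, and restrict $q_2$ to a dyadic interval of size $Q_2$.

We now argue as in the treatment of Type III sums in [17]; compare also [18]. Put $\ell=mn$ and note that $\|\alpha*\beta\|_2^2\ll\Delta^{1+\varepsilon}$. By Cauchy's inequality, the square of the present part of $\mathcal B$ is
$$\ll Q^\varepsilon\frac{Q\Delta}{Q_2}\sum_{q_1}\sum_{q_2,q_2'}\Big|\sum_{\ell\ll\Delta}f(\ell)\Big|,\qquad f(\ell)=\mathrm{Kl}_3(a\ell;q_1q_2)\overline{\mathrm{Kl}_3(a'\ell;q_1q_2')},$$
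where $a$ and $a'$ are units.

The function $f$ has period $\mathfrak q=q_1[q_2,q_2']\ll QQ_2$. Its Fourier coefficients $\hat f(x)=\mathfrak q^{-1}\sum_{\ell\bmod\mathfrak q}f(\ell)e(-x\ell/\mathfrak q)$ factor over the prime powers in $\mathfrak q$. For a prime $p\nmid aa'$ we have
$$\sum_{\ell\bmod p}\mathrm{Kl}_3(a\ell;p)e(x\ell/p)\ll\sqrt p\qquad\text{for all }x,$$
$$\sum_{\ell\bmod p}\mathrm{Kl}_3(a\ell;p)\overline{\mathrm{Kl}_3(a'\ell;p)}e(x\ell/p)\ll\sqrt p\qquad\text{for }p\nmid x.$$
The first bound reduces to Weil's. The second is [17, Proposition 6.11].

Estimating the factor at the squarefull part of $q_1$ absolutely, we obtain
$$\hat f(x)\ll Q^\varepsilon P\,\mathfrak q^{-1/2}(x,\mathfrak q)^{1/2},\qquad\hat f(0)\ll Q^\varepsilon(q_2,q_2')/Q_2.$$
Completion gives
$$\sum_{\ell\ll\Delta}f(\ell)\ll Q^\varepsilon\big(\Delta(q_2,q_2')/Q_2+P(QQ_2)^{1/2}\big).$$
Hence the square in question is
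$$\ll Q^{2+\varepsilon}\Delta^2\Big(\frac1{Q_2}+\frac{P(QQ_2)^{1/2}}\Delta\Big)\ll Q^{2+\varepsilon}\Delta^2P^{-2}.$$
This proves (27).

**9.** We can now show that in all cases
$$\mathcal J\ll T^{1-\eta/2+\varepsilon}.\tag{28}$$
If $C\le T^{1/2-\eta}$, this follows from (26). We may therefore assume that $R$ and $C$ both lie in $[T^{1/2-\eta},T^{1/2+\eta}]$. If $N\le T^{1/10}$, then (21) gives $\mathcal J\ll T^{19/20+2\eta}$. So assume also that $N>T^{1/10}$.

By (25), the tuples with $d>T^{5\eta}$ contribute $O(T^{1-\eta/2+\varepsilon})$. For the other tuples we have
$$Q\ge T^{1/2-6\eta},\qquad T^{8\eta}\le P\le T^{17\eta/2},\qquad M_1\ge T^{1/4-12\eta},\qquad N_1\ge T^{1/10-10\eta}.$$
Also $M_1N_1\le QT^{2\eta}$, by (23).

If $\Delta<Q/P$, we estimate $\mathcal B$ absolutely. If $\Delta\ge Q/P$, then $M_2\ge M_1T^{-11\eta}$ and $N_2\ge N_1T^{-11\eta}$, so (27) applies. In either case $\mathcal B\ll T^{2\eta+\varepsilon}Q^2/P$.

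Since $Rd_1d_2Q\le T$, each contribution (24) is $\ll T^{1-6\eta+\varepsilon}$. There are $O(T^{5\eta+\varepsilon})$ such tuples, and (28) follows.

Combining (5), (18) and (28), we have proved the following.

**Theorem.** *Let $L(s)=\sum\lambda(n)n^{-s}$ be attached to a holomorphic or Maass Hecke cusp form for $\mathrm{PSL}(2,\mathbb Z)$, generating the representation $A$, and let $w\in C_c^\infty(0,\infty)$. Then, for $T\ge2$ and every $\varepsilon>0$,*
$$\int_{-\infty}^\infty\big|L(\tfrac12+it)\big|^2\zeta(\tfrac12+it)\,w\Big(\frac tT\Big)dt=\int_0^\infty\Big(c_1\log\frac t{2\pi}+c_0\Big)w\Big(\frac tT\Big)dt+O_{A,w,\varepsilon}\big(T^{1-\frac1{20000}+\varepsilon}\big).$$
*The constants are defined by (15) and (17). In particular,*
$$c_1=\frac{12}{\pi^2}\,L(1,\mathrm{sym}^2A)\,L(1)\prod_p\Big(1-\frac{\lambda(p)}{p(p+1)}\Big)\ne0.$$

The closest earlier results have total degree at most four. They are the mean squares of Good [9] and Motohashi [16], the fourth moment of the zeta-function [15], Kwan's formula for $\mathrm{GL}(3)$ and $\mathrm{GL}(1)$ [13], and the mixed moments in [6]. Cuspidal moments of higher total degree have been evaluated with the help of an average over characters and moduli; see Chen and Lin [7] and Sharma [18]. We know of no published cuspidal asymptotic formula in $t$ alone of total degree above four in which the holomorphic and the antiholomorphic parts both have degree at least two.

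In twisted mean squares such as that of [1], the admissible length of the twist depends on the available approximation to the Ramanujan–Selberg conjecture. Estimate (13) removes this dependence on average over the twist. The sequence of Poisson summation, reciprocity and Voronoi summation in Sections 6 and 7 is related to the argument of [5]. The use of [11] at the point where two methods meet is modelled on its role in the second moment of character twists [2], [11].

We have not tried to optimize the exponent. The argument needs a smooth weight, and it does not reach total degree six.
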